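\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{defn}[thm]{\sc Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bc}{\mathbb C}
\newcommand{\bz}{\mathbb Z}
\newcommand{\ba}{\mathbb A}
\newcommand{\co}{\mathcal O}
\newcommand{\cc}{\mathcal C}
\newcommand{\cj}{\mathcal J}
\newcommand{\ca}{\mathcal A}
\newcommand{\cl}{\mathcal L}
\newcommand{\kk}{\mathsf k}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Bun}{Bun}

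\begin{document}

\title{Projective bundles on curves and stable irrationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we answer in the negative the rationality question for moduli spaces of principal $\PGL(r)$-bundles, and we do so on every smooth complex projective curve $C$ of genus at least three. For all but finitely many primes $p$, and for every multiple $r$ of $p$, no component of the moduli space of semistable $\PGL(r)$-bundles on $C$ is stably rational, or even retract rational. The curve need not be general. The obstruction is a class of degree seven in Milnor $K$-theory, which is studied at a prime of good reduction by means of the Hodge--Tate map and of the zeros of logarithmic differential forms.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

Let $C$ be a smooth connected projective curve of genus $g\geq 2$ over $\bc$ and let $r\geq 2$. A principal $\PGL(r)$-bundle on $C$ has a topological type $\delta\in\bz/r$. Let $M(C,r,\delta)$ be the moduli space of semistable $\PGL(r)$-bundles of type $\delta$ \cite{ram}. It is an irreducible, unirational projective variety. If $\xi$ is a line bundle whose degree is congruent to $\delta$, then $M(C,r,\delta)$ is the quotient of the moduli space $\SU_C(r,\xi)$ of semistable vector bundles with determinant $\xi$ by the group of $r$-torsion line bundles.

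The purpose of this work is to study the rationality of $M(C,r,\delta)$. When $r$ and $\delta$ are coprime, $\SU_C(r,\xi)$ is rational by a theorem of King and Schofield \cite{ks}, and one may ask whether the quotient is rational as well. Biswas, Hogadi and Holla \cite{bhh} took up this question. They proved that a desingularization of $M(C,r,\delta)$ always has trivial Brauer group, so that the obstruction of Artin and Mumford \cite{am} vanishes. We know of no result in the literature which decides the question for any $r$ when $g\geq3$.

We shall see that these spaces are irrational for most $r$, whatever the curve. Arguments by degeneration usually say nothing about a prescribed member of a family. So we keep the curve fixed and work over a large $p$-adic field $L$, at a prime where $C$ has good reduction. We exhibit two $L$-points of the moduli space which cannot be joined by a rational curve defined over $L$.

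Say that $C$ has {\em good reduction at $p$} if there is a real valuation $v$ of $\bc$ with $v(p)=1$ such that $C$ has a smooth proper model over the valuation ring. Every curve has good reduction at all but finitely many primes. Recall from \cite{sal1} that a variety is {\em retract rational} if the identity of some dense open subset factors through an open subset of an affine space. Stably rational varieties are retract rational. Our results are the following.

\begin{theorem*}[see \ref{main} and \ref{complex}]
Let $C$ be any smooth connected complex projective curve of genus $g\geq3$.
\begin{enumerate}
\item Let $p>14g-6$ be a prime at which $C$ has good reduction. Then $M(C,r,\delta)$ is not retract rational for any multiple $r$ of $p$ and any $\delta\in\bz/r$.
\item There is a finite set of primes $S(C)$ such that $M(C,r,\delta)$ is not stably rational, for any $\delta$, as soon as $r$ has a prime factor outside $S(C)$.
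\end{enumerate}
\end{theorem*}

Thus on each curve the ranks which are left undecided form a set of density zero. For the Klein quartic, the theorem applies to every $r$ with a prime factor at least $37$. We prove nothing about genus two, about ranks all of whose prime factors lie in $S(C)$, or about the spaces $\SU_C(r,\xi)$ themselves.

The paper has three parts. Part I (\S2 and \S3) relates symbols and torsion line bundles to differential forms. In Part II we study Brauer classes split by an \'etale cyclic cover (\S4) and deduce that a certain invariant is constant along rational curves (\S5). In Part III we construct a Brauer class of small index on which the invariant does not vanish (\S6) and pass to the moduli spaces (\S7). An identity between symbols is proved in the appendix.

\subsubsection{The idea in outline}
Suppose for simplicity that $r=p$. Over an extension $L$ of the ground field, a $\PGL(p)$-bundle on $C_L$ has a Brauer class $\beta$ of index dividing $p$. Up to a constant class,
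\[
\beta=\sum_i\{x_i,f_i\},\qquad x_i\in L^*,
\]
where the functions $f_i$ represent a basis of $H^1(C,\mu_p)$. If we ignored the index, we could move all the $x_i$ to $1$ along a line. The bound on the index is what prevents this. At a point of a one-parameter family where the $x_i$ ramify, it forces the limiting class to be split by an \'etale cyclic cover of degree $p$.

We therefore look for a property of classes split by such covers which fails for other classes of index $p$. Modulo $p$, each $\dlog f_i$ is a holomorphic form $\omega_i$, and $\beta$ has a ``derivative'' $\sum\dlog x_i\otimes\omega_i$. If $\beta$ is split by a $p$-th root of $f$, this tensor is locally a multiple of $\dlog f$. The latter form has only $2g-2$ zeros, and it follows that the tensor is globally proportional to $\dlog f$, with an error of valuation at least $1/(2g-1)$.

On the other hand, $\beta$ has index dividing $p$ as soon as all the $x_i-1$ have valuation greater than $1/(p-1)$, since local lifts of Frobenius then split it. In this way we obtain tensors of rank three whose size is of the order of $1/p$ in valuation. When $p$ is large compared with $g$ the two scales are well separated. A product of symbols turns this separation into an invariant.

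\subsubsection{Related works}
The closest earlier work is \cite{bhh}, which followed the computation of the Brauer group of the moduli stack in \cite{bh}. The use of cohomology classes of degree greater than two as obstructions to rationality goes back to Colliot-Th\'el\`ene and Ojanguren \cite{cto}. We only need the residues of our class to vanish over certain $p$-adic fields. Differential forms in characteristic $p$ were used against rationality by Koll\'ar \cite{kol} and, together with the specialization method of \cite{voi,ctp}, by Totaro \cite{tot}. The detection of mod $p$ cohomology classes of a function field by $p$-adic differential forms is due to Bloch and Esnault \cite{be}; see also \cite{fkw}.

Lemma \ref{exp} is an elementary case of constructions of Bloch--Kato \cite{bk} and Kurihara \cite{kur}. The role of the zeros of $\dlog f$ in the reduction of a $\mu_p$-cover is familiar from Green and Matignon \cite{gm}. In \S6 we split Brauer classes by extracting roots of a $p$-basis and then patch, as Parimala and Suresh do in \cite{ps}. The patching theorem is Mehmeti's extension \cite{meh} of that of Harbater, Hartmann and Krashen \cite{hhk}.

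\subsubsection{Notations and Conventions}
Except in \ref{complex} and the examples which follow it, we work in the following setting.
{\renewcommand{\labelenumi}{{\rm(\alph{enumi})}}
\begin{enumerate}
\item $g\geq 3$ is an integer and $p>14g-6$ is a prime. We put
\[
\ve=\frac1{p-1},\qquad \lambda=\frac1{2g-1}.
\]
The hypothesis on $p$ says that $7\ve<\lambda$.
\item $r=nr'$, where $n>1$ is a power of $p$ and $r'$ is prime to $p$.
\item $K$ is an algebraically closed field of characteristic zero, complete for a real valuation $v$ with $v(p)=1$. We write $|\cdot|=p^{-v(\cdot)}$. For a rational number $m$, the symbol $p^m$ denotes an element of $K$ of valuation $m$. Valued extensions $E$ of $K$ are always real valued, and $\co_E$ is the valuation ring. The valuation of an element of a finite free $\co_E$-module is the least valuation of its coordinates.
\item $\cc$ is a smooth proper curve over $\co_K$ with connected fibres of genus $g$, and $C=\cc_K$. We fix $y_0\in C(K)$. We put $\Lambda=H^0(\cc,\Omega^1_{\cc/\co_K})$, a free module of rank $g$ whose formation commutes with base change, and $\Lambda_E=\Lambda\otimes\co_E$.
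\item For a field $E\supset K$ we put $\kk_q(E)=K^M_q(E)/p$. We fix compatible roots of unity in $K$ and write $(x,f)_n$ for the class of the symbol algebra of degree $n$. By the Merkurjev--Suslin theorem we identify $\kk_2(E)$ with $\Br(E)[p]$, so that $\{x,f\}=\frac np(x,f)_n$. A symbol with an entry in $K^*$ is divisible by $n$. In particular $\{x,x\}=\{x,-1\}$ vanishes modulo $n$.
\item The index of a Brauer class on a curve means its index over the function field. For residues, specializations and norms we refer to \cite{gs}.
\end{enumerate}}

\begin{center}\underline{\sc Part I}\end{center}

\section{Preliminaries}

We shall use the following known facts. All fields contain $K$.

\begin{itemize}
\item[(F1)] Let $E$ be a complete valued field, $i\geq1$, and $v(z)>v(i)+\ve$. Then $1+z=u^i$ for some $u\in E$ with $v(u-1)=v(z)-v(i)$. Indeed one takes $u=\exp(i^{-1}\log(1+z))$.
\item[(F2)] Let $a\in E^*$ and $b\in\kk_2(E)$. If $\{a\}\,b=0$, then $b$ is a norm from $\kk_2(E(a^{1/p}))$. For fields without extensions of degree prime to $p$ this is \cite[Proposition 5.2]{voe} combined with the Merkurjev--Suslin theorem. The general case follows by transfer.
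\item[(F3)] Let $b\in\Br(E)$ and let $a\in E^*$ not be a $p$-th power. Then the index of $b+\{s,a\}$ over $E(\!(s)\!)$ is $p$ times the index of $b$ over $E(a^{1/p})$. This is the formula of Nakayama and Witt \cite[Theorem 5.15]{jw}.
\item[(F4)] If $A$ is a central simple algebra of degree $r$, then the index of $\frac rp[A]$ divides $p$ \cite[Theorem 5.5]{sal2}.
\end{itemize}

\subsubsection{Gauss fields}

\begin{defn}
A {\em Gauss field} is the completion $F$ of a finitely generated valued extension $F^\circ$ of $K$ whose residue field extension has the same transcendence degree as $F^\circ/K$.
\end{defn}

A finite extension of a Gauss field is a Gauss field, by Krasner's lemma. Choose $u_1,\dots,u_N\in F^\circ$ which lift a separating transcendence basis of the residue field. Then $F$ is finite over the completion $F_0$ of $K(u_1,\dots,u_N)$ for the Gauss norm. By the stability theorem (\cite[5.3.2]{bgr}, \cite{kuh}) this extension has no defect. As $v(K^*)$ is divisible, $F/F_0$ is therefore unramified. In particular $F^*=K^*\co_F^*$, and the continuous derivations $\partial_k=\partial/\partial u_k$ preserve $\co_F$. Put
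\[
\Omega_F=\bigoplus_k\co_F\,du_k,\qquad \Omega^q_F=\bigwedge\nolimits^q\Omega_F .
\]
The ring $\co_F/p$ is \'etale over a localization of $(\co_K/p)[u_1,\dots,u_N]$, and every element of $\co_K/p$ is a $p$-th power. Hence $\Omega^q_F/p=\Omega^q_{\co_F/\bz}/p$. Since $\dlog x\in\Omega_F$ for all $x\in F^*$, we have a homomorphism of graded rings
\[
\dlog:\kk_*(F)\longrightarrow\Omega^*_F/p .
\]

\begin{lem}\label{exp}
Let $F$ be a Gauss field, $q\geq1$, and let $\alpha\in\kk_q(F)$ satisfy $\dlog\alpha\equiv0\bmod p^\lambda$. Then $\{w\}\,\alpha=0$ for every $w\in F$ with $v(w-1)>1+\ve-\lambda$.
\end{lem}

\begin{proof}
Write $w=1+\varpi$, where we may assume $\varpi\neq0$. Since $\lambda<1/2$ we have $2v(\varpi)>1+\ve$. By (F1), the map $a\mapsto\{1+\varpi a\}$ from $\co_F$ to $\kk_1(F)$ is additive and kills $p^\lambda\co_F$. We claim that
\[
\mathsf e(a\dlog b_1\wedge\dots\wedge\dlog b_q)=\{1+\varpi a,b_1,\dots,b_q\}\qquad(a\in\co_F,\ b_i\in\co_F^*)
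\]
defines an additive map $\Omega^q_{\co_F/\bz}\to\kk_{q+1}(F)$.

By \cite[Lemma 4.2]{bk}, $\Omega^q_{\co_F/\bz}$ is the quotient of $\co_F\otimes(\co_F^*)^{\otimes q}$ by relations of two kinds. The first kind kills the tensors in which two of the $b_i$ are equal, and $\mathsf e$ respects it. The second kind says that, for units $a_j$, the element $\sum_j a_j\otimes a_j\otimes b_2\otimes\dots\otimes b_q$ depends only on $\sum_ja_j$. The Steinberg relation gives $\{1+\varpi a,a\}=-\{1+\varpi a,-\varpi\}$, which is additive in $a$. This proves the claim.

The map $\mathsf e$ factors through $\Omega_F^q/p^\lambda$. Since $\alpha$ is a sum of symbols whose entries are units, we get $\{w\}\,\alpha=\mathsf e(\dlog\alpha)=0$.
\end{proof}

\subsubsection{Outline of proof strategy}
The argument has four steps.

\smallskip
\noindent\fbox{\parbox{0.97\textwidth}{1. Attach forms $\omega_i\in\Lambda$ to torsion line bundles, and choose three of them which are nearly independent modulo the maximal ideal (\ref{ht}).}}

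\noindent\fbox{\parbox{0.97\textwidth}{2. Bound the derivative of a Brauer class which is split by an \'etale cyclic cover (\ref{key}).}}

\noindent\fbox{\parbox{0.97\textwidth}{3. Deduce that an invariant $\Psi$ is constant in rational families of classes of index dividing $p$ (\ref{constant}).}}

\noindent\fbox{\parbox{0.97\textwidth}{4. Construct a $\PGL(r)$-bundle for which $\Psi\neq0$ (\ref{index}, \ref{nonzero}), and move it to general position (\ref{point}).}}

\section{Torsion line bundles and differential forms}

This section attaches holomorphic forms to the torsion line bundles on $C$ and describes the $p$-torsion Brauer classes on $C$ after an extension of the ground field.

Let $\cj$ be the Jacobian of $\cc$, an abelian scheme over $\co_K$. Choose line bundles $\cl_1,\dots,\cl_{2g}$ on $\cc$ which form a basis of $\cj[n](\co_K)=\cj[n](K)$, and trivialize their $n$-th powers. The $n$-th power of a non-zero rational section of $\cl_i$ is a function $f_i\in K(C)^*$, which we fix. The $n$-th power of a local generator is a local unit $\tilde f_i$ on $\cc$, and $f_i/\tilde f_i$ is an $n$-th power in $K(C)$. The $f_i$ represent a basis of $H^1(C,\mu_n)$, and hence also one of $H^1(C,\mu_p)$.

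The local forms $\dlog\tilde f_i$ agree modulo $p$, so they define an element of $\Lambda/p$. Choose a lift $\omega_i\in\Lambda$.

Let $F$ be a Gauss field. We call a point $y\in C(F)=\cc(\co_F)$ {\em non-constant} if it is not in $C(K)$. Such a point defines an embedding $K(C)\to F$, written $f\mapsto f(y)$, and an $\co_F$-linear map $y^*:\Lambda_F\to\Omega_F$. Since $f_i(y)/\tilde f_i(y)$ is a $p$-th power,
\begin{equation}\label{dlogf}
\dlog f_i(y)\equiv y^*\omega_i\pmod p .
\end{equation}

\begin{prop}\label{ht}
After renumbering, the element $\omega_1\wedge\omega_2\wedge\omega_3$ of $\bigwedge^3\Lambda$ has valuation at most $3\ve$.
\end{prop}

\begin{proof}
The Abel--Jacobi map based at $y_0$ identifies $\Lambda$ with the invariant forms on $\cj$, and so identifies $\Lambda/p$ with the invariant forms on $\cj[p]$. The Hodge--Tate map sends a character $\chi:\cj[p]\to\mu_p$ to $\chi^*(dz/z)\in\Lambda/p$. By a theorem of Fargues \cite[Th\'eor\`emes 2 and 3]{far}, valid for $p\neq2$, the $\co_K$-span of its image contains $p^\ve\Lambda/p\Lambda$.

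This image is generated by the $\omega_i$ (compare \cite{col}). We recall the reason. Pushing out $[p]:\cj\to\cj$ along $\chi$ gives a $\mu_p$-torsor on $\cj$, and restriction to $\cc$ identifies the characters $\chi$ with the $\mu_p$-torsors on $\cc$. Near the origin of $\cj$ the torsor is given by a unit $\phi$. Then $[p]^*\phi=u^p$, for a unit $u$ whose restriction to $\cj[p]$ is a constant multiple of $\chi$. Write $\dlog\phi=\sum a_k\nu_k$ in a basis of invariant forms. The $a_k$ are constant modulo $p$, since $\dlog\phi$ is a global form modulo $p$. As $[p]^*\nu_k=p\nu_k$, we find $\dlog u=\sum([p]^*a_k)\nu_k$. Restricting to $\cj[p]$ gives $\chi^*(dz/z)=\sum a_k(0)\nu_k$, which is $\dlog\phi$ modulo $p$.

It follows that $p^{3\ve}\bigwedge^3\Lambda$ lies in the span of $p\bigwedge^3\Lambda$ and the $\omega_i\wedge\omega_j\wedge\omega_k$. Since $3\ve<1$, one of the latter has valuation at most $3\ve$.
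\end{proof}

\begin{lem}\label{brauer}
Let $E\supset K$ be a field. The classes $(x,f_i)_n$ with $x\in E^*$ lie in $\Br(C_E)$ and vanish at $y_0$. Every $\beta\in\Br(C_E)[p]$ can be written
\[
\beta=\beta(y_0)+\sum_{i=1}^{2g}\{x_i,f_i\},\qquad x_i\in E^*.
\]
\end{lem}

\begin{proof}
The first assertion holds because $f_i$ represents a class in $H^1(C,\mu_n)$ and $K$ is algebraically closed. By the Kummer sequence, $\beta$ lifts to $H^2(C_E,\bz/p)$. By the K\"unneth formula this group is
\[
H^2(E)\oplus\big(H^1(E)\otimes H^1(C)\big)\oplus H^2(C).
\]
The last summand is generated by the class of $\co(y_0)$, which dies in the Brauer group.
\end{proof}

\begin{center}\underline{\sc Part II}\end{center}

\section{Brauer classes split by an \'etale cyclic cover}

Our goal here is to show that, for a class split by the cover attached to a form $\omega$, all the derivatives are nearly proportional to $\omega$. We begin with a remark on polynomials. We write $|P|_{z,R}$ for the supremum norm of $P$ on the closed disc of centre $z$ and radius $R$.

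\begin{lem}\label{disc}
Let $P,Q$ be monic polynomials over a complete valued field, with all their roots in the open unit disc and with $\deg Q<\deg P$. Then $P$ has a root $z$ such that $|Q|_{z,R}\geq R^{-1}|P|_{z,R}$ for all $0<R\leq1$.
\end{lem}

\begin{proof}
Call the {\em excess} of a disc the number of roots of $P$ in it minus the number of roots of $Q$, counted with multiplicity in an algebraic closure. The unit disc has positive excess. As the radius decreases, the roots in a disc are distributed among smaller discs, and if the first disc has positive excess then so does one of the smaller ones. The distribution changes at only finitely many radii. Hence there is a root $z$ of $P$ such that all closed discs of centre $z$ have positive excess. The function $\log(|Q|_{z,R}/|P|_{z,R})$ of $\log R$ vanishes at $R=1$, and its slope is minus the excess.
\end{proof}

For the rest of this section, $F$ is a Gauss field with derivations $\partial_k$. Let $e_i\in\bz$ and $x_i\in F^*$ for $1\leq i\leq 2g$, and put
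\[
f=\prod_if_i^{e_i},\qquad \omega=\sum_ie_i\omega_i\in\Lambda,\qquad \theta_k=\sum_i\frac{\partial_kx_i}{x_i}\,\omega_i\in\Lambda_F .
\]
We assume that there is an $h\in F(C)^*$ such that
\begin{equation}\label{split}
\sum_i\{x_i,f_i\}=\{h,f\}\quad\text{in }\kk_2(F(C)).
\end{equation}

\begin{prop}\label{key}
For every $k$, the element $\omega\wedge\theta_k$ of $\bigwedge^2\Lambda_F$ has valuation at least $\lambda$.
\end{prop}

\begin{proof}
We may assume that $v(\omega)<\lambda$. Write
\[
\omega=c\,\omega',\qquad \theta_k=c_1\omega'+c_2\theta',
\]
where $c\in\co_K$, $c_1,c_2\in\co_F$, $\omega'\in\Lambda$, and $\omega',\theta'$ are part of a basis of $\Lambda_F$. We have to show that $v(cc_2)\geq\lambda$.

The reduction of $\theta'/\omega'$ is a non-constant function on the special fibre of $\cc_{\co_F}$, so it has a pole. This pole is a zero of the reduction of $\omega'$. It is therefore defined over the residue field of $K$, and the formal completion of $\cc$ there has ring $\co_K[\![t]\!]$. By Weierstrass preparation,
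\[
\omega'=P(t)\cdot(\text{unit})\cdot dt,\qquad \theta'=Q(t)\cdot(\text{unit})\cdot dt,
\]
where $P\in\co_K[t]$ and $Q\in\co_F[t]$ are as in Lemma \ref{disc}, and $\deg P\leq2g-2$. Let $z\in K$ be the root given by that lemma. Choose $\rho\in K$ with
\[
v(\rho)=\lambda\,(1-v(c)).
\]

Let $F_1$ be the completion of $F(T)$ for the Gauss norm. It is a Gauss field with coordinates $u_1,\dots,u_N,T$. The substitution $t=z+\rho T$ defines an embedding $F(C)\to F_1$ and a non-constant point $y\in C(F_1)$. Each form $y^*\omega_i$ is a multiple of $dT$, because $z$ and $\rho$ lie in $K$. We have
\[
|y^*\omega|=|c\rho|\,|P|_{z,|\rho|}\geq|c|\,|\rho|^{2g-1}=|p| .
\]
Apply $\dlog$ to \eqref{split} in $F_1$ and take the component along $du_k\wedge dT$. By \eqref{dlogf} we obtain
\[
y^*\theta_k\equiv\frac{\partial_kh}h\;y^*\omega\pmod p .
\]
Since $\partial_kh/h\in\co_{F_1}$, it follows that $|y^*\theta_k|\leq|y^*\omega|$. Dividing by $y^*\omega'$ gives
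\[
\Big|c_1+c_2\,\frac{y^*\theta'}{y^*\omega'}\Big|\leq1 .
\]
Now $|c_1|\leq1$, while $|y^*\theta'/y^*\omega'|\geq|\rho|^{-1}$ by the choice of $z$. Hence $|c_2|\leq|\rho|$, and $v(cc_2)\geq v(c)+\lambda(1-v(c))\geq\lambda$.
\end{proof}

\begin{cor}\label{twopoints}
Let $y_1,y_2\in C(F)$ be non-constant points. Put $\gamma_j=\{f(y_j)\}$ and $b_j=\sum_i\{x_i,f_i(y_j)\}$. If $w\in F$ satisfies $v(w-1)>1+\ve-\lambda$, then
\[
\{w\}\,(\gamma_1b_2+\gamma_2b_1)=0\quad\text{in }\kk_4(F).
\]
\end{cor}

\begin{proof}
By \eqref{dlogf} we have $\dlog\gamma_j=y_j^*\omega$ and $\dlog b_j=\sum_kdu_k\wedge y_j^*\theta_k$ modulo $p$. Thus
\[
\dlog(\gamma_1b_2+\gamma_2b_1)=-\sum_kdu_k\wedge\big(y_1^*\omega\wedge y_2^*\theta_k+y_2^*\omega\wedge y_1^*\theta_k\big).
\]
The expression in brackets is an alternating $\co_F$-bilinear function of $(\omega,\theta_k)$. By Proposition \ref{key} it is divisible by $p^\lambda$, and Lemma \ref{exp} applies.
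\end{proof}

\section{An invariant of rational families}

In this section we define the obstruction and prove that it is constant along rational curves.

\subsubsection{The test field}
Let $L$ be the completion of the function field of $C^3\times\ba^4$ for the valuation given by the special fibre of $\cc^3\times\ba^4_{\co_K}$. It is a Gauss field. It comes with three non-constant points $y_1,y_2,y_3\in C(L)$ and with the coordinates $t_1,\dots,t_4\in\co_L$. Choose a rational number $m$ with
\[
\ve<m<\lambda/7,
\]
and put
\begin{equation}\label{w}
w=1+p^{\,1-\lambda+m}\,t_4\in L .
\end{equation}
Then $v(w-1)>1+\ve-\lambda$.

\begin{defn}\label{psi}
For a field $E\supset L$ and $\beta\in\Br(C_E)[p]$, put
\[
\Psi(\beta)=\{w\}\prod_{j=1}^3\big(\beta(y_j)-\beta(y_0)\big)\in\kk_7(E).
\]
\end{defn}

This is compatible with extensions of the field $E$.

\begin{prop}\label{residue}
Let $F$ be a finite extension of $L$ and let $E=F(\!(s)\!)$. If $\beta\in\Br(C_E)$ has index dividing $p$, then the residue of $\Psi(\beta)$ in $\kk_6(F)$ is zero.
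\end{prop}

\begin{proof}
The group $E^*/E^{*p}$ is generated by $F^*$ and $s$. So by Lemma \ref{brauer} we can write
\[
\beta=D+b+\{s,af\},\qquad b=\sum_i\{x_i,f_i\},\qquad f=\prod_if_i^{e_i},
\]
with $D\in\Br(F)[p]$ and $a,x_i\in F^*$. If $p$ divides all the $e_i$, then $\Psi(\beta)$ comes from $F$ and there is nothing to prove. Assume that this is not so.

Then $af$ is not a $p$-th power in $F(C)$, and it defines a connected \'etale cyclic cover $C'\to C_F$ of degree $p$. The index of $\beta$ over $F(C)(\!(s)\!)$ divides $p$. By (F3), $D+b$ is split by $F(C')$, and hence vanishes in $\Br(C')$. The points of $C'$ above $y_0$ have residue field $F'=F(a^{1/p})$, and $b(y_0)=0$. Therefore $D=\{c,a\}$ for some $c\in F^*$. Replacing $s$ by $cs$ and $x_i$ by $x_ic^{-e_i}$, we may assume that $D=0$. Then $b$ is split by $C'$, so that
\begin{equation}\label{cyclic}
b=\{h,af\}\quad\text{for some }h\in F(C)^*.
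\end{equation}

Put $\gamma_j=\{f(y_j)\}$ and $b_j=b(y_j)$. Then $\beta(y_j)-\beta(y_0)=b_j+\{s\}\gamma_j$. As $\{s,s\}=0$, the residue of $\Psi(\beta)$ is, up to sign,
\[
R=\{w\}\,(\gamma_1b_2b_3+\gamma_2b_1b_3+\gamma_3b_1b_2).
\]
Setting $\sigma_{jl}=\{w\}(\gamma_jb_l+\gamma_lb_j)$, we have
\begin{equation}\label{twoR}
2R=\sigma_{12}b_3+\sigma_{13}b_2+\sigma_{23}b_1 .
\end{equation}

Over the Gauss field $F'$, the relation \eqref{cyclic} becomes \eqref{split}. By Corollary \ref{twopoints}, each $\sigma_{jl}$ vanishes over $F'$.

Next, $\{af\}\,b=0$ by \eqref{cyclic}. Also $\{f\}\,b=0$, because $\{f,f_i\}$ lies in $\kk_2(K(C))$, which is zero by Tsen's theorem. Hence $\{a\}\,b=0$ in $\kk_3(F(C))$. The $f_i$ are units at the points $y_j$, so specialization gives $\{a\}\,b_j=0$. By (F2), each $b_j$ is a norm from $F'$.

By the projection formula, each term of \eqref{twoR} is zero. Since $p$ is odd, $R=0$.
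\end{proof}

\begin{thm}\label{constant}
Let $V\subset\ba^1_L$ be a dense open subset and let $\ca$ be an Azumaya algebra of degree $r$ on $C\times_KV$. Then $\Psi\big(\frac rp[\ca_z]\big)\in\kk_7(L)$ does not depend on $z\in V(L)$.
\end{thm}

\begin{proof}
Put $\beta=\frac rp[\ca]$ and $E=L(V)$. By (F4), the index of $\beta_E$ divides $p$. The completion of $E$ at a closed point of $\ba^1_L$ is isomorphic over $L$ to $F(\!(s)\!)$, with $F/L$ finite. By Proposition \ref{residue}, all the residues of $\Psi(\beta_E)$ vanish. Milnor's split exact sequence \cite[\S7.2]{gs} shows that $\Psi(\beta_E)$ comes from $\kk_7(L)$.

The classes $\beta(y_j)-\beta(y_0)$ lie in $\Br(V)[p]$, and specialization is multiplicative. So the specialization of $\Psi(\beta_E)$ at $z\in V(L)$ is $\Psi(\beta_z)$.
\end{proof}

\begin{center}\underline{\sc Part III}\end{center}

\section{Brauer classes of small index}

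We now produce a class which comes from a $\PGL(r)$-bundle and is detected by $\Psi$. With $L$, $t_i$ and $m$ as in \S5, put
\begin{equation}\label{B}
x_i=1+p^mt_i\quad(i=1,2,3),\qquad B=\sum_{i=1}^3(x_i,f_i)_n\in\Br(C_L).
\end{equation}

\subsubsection{The index}

\begin{lem}\label{local}
Let $E$ be a complete valued extension of $L$ and let $y\in C(E)$. Then the index of $B(y)\in\Br(E)$ divides $n$.
\end{lem}

\begin{proof}
By a {\em chart} for $E$ we mean a local ring $A$ of an \'etale $\co_K[t]$-algebra, together with a local $\co_K$-homomorphism $A\to\co_E$. Call an element of $K_2(E)/n$ {\em small} for this chart if it is a sum of symbols $\{x,\phi\}$ with $x\in E$, $v(x-1)>\ve$, and $\phi$ in the image of $A^*$. The point $y$ extends to $\co_E$, and the local ring of $\cc$ at its reduction gives a chart. The class $B(y)$ is the image of the small element $\sum\{x_i,\tilde f_i(y)\}$.

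Given a chart, let $E_1$ be obtained from $E$ by adjoining a $p$-th root of the image of $t$. A localization $A_1$ of $A[t_1]/(t_1^p-t)$ is a chart for $E_1$, with coordinate $t_1$. We claim that every small element becomes $p$ times a small element over $E_1$. Since $[E_1:E]$ divides $p$, the lemma follows by applying the claim $\log_pn$ times.

Let $\{x,\phi\}$ be one of the symbols above. The relative Frobenius of an \'etale morphism is an isomorphism, so $A/p$ is generated over $(\co_K/p)[t]$ by $p$-th powers. Hence $\phi$ is a $p$-th power in $A_1/p$, and we can write
\[
\phi=\psi^p(1-pb),\qquad \psi\in A_1^*,\ b\in A_1 .
\]
We may assume that $b$ is a unit. Indeed, if it is not, then $1+b-pb$ is a unit, $(1-p)(1-pb)=1-p(1+b-pb)$, and $1-p$ is a $p$-th power in $\co_K^*$.

By Lemma \ref{symbol} of the appendix, $\{x,1-pb\}=\{u,pb\}$ in $K_2(E_1)/n$, where $v(u-1)>1+\ve$. By (F1), $u=x'^{\,p}$ with $v(x'-1)>\ve$. Since $p\in K^*$, we obtain
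\[
\{x,\phi\}=p\big(\{x,\psi\}+\{x',b\}\big)\quad\text{in }K_2(E_1)/n,
\]
as claimed.
\end{proof}

We use the following local-global principle of Mehmeti \cite[Theorem 3.11 and Corollary 3.18]{meh}. Let $L$ be a complete, non-trivially valued ultrametric field and let $\mathcal F$ be the function field of a normal projective curve over $L$. Let $X$ be a smooth $\mathcal F$-variety with an action of a connected rational linear algebraic group $G$, such that $G(E)$ acts transitively on $X(E)$ for every field $E\supset\mathcal F$. Suppose that $X$ has a point over the completion of $\mathcal F$ at each non-trivial real valuation which either extends that of $L$ or is trivial on $L$. Then $X(\mathcal F)\neq\emptyset$.

\begin{prop}\label{index}
The index of $B$ divides $n$.
\end{prop}

\begin{proof}
Let $A$ be the tensor product of the three symbol algebras in \eqref{B}, over $\mathcal F=L(C)$. Let $X$ be the variety of its right ideals of reduced dimension $n$. Then $X(E)\neq\emptyset$ if and only if $\ind(A_E)$ divides $n$. The rational group $\mathrm{GL}_1(A)$ acts on $X$ in the required way \cite[\S5]{hhk}.

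If a valuation of $\mathcal F$ extends that of $L$, we apply Lemma \ref{local} to the completion and its tautological point of $C$. If it is trivial on $L$, it comes from a closed point $y$ of $C_L$. As $B$ is unramified, its index over the completion is that of $B(y)$, and we apply Lemma \ref{local} to the finite extension $L(y)$ of $L$.
\end{proof}

\subsubsection{The invariant}

\begin{prop}\label{nonzero}
$\Psi\big(\frac rpB\big)\neq0$ in $\kk_7(L)$.
\end{prop}

\begin{proof}
We have $\frac rpB=r'\sum_{i=1}^3\{x_i,f_i\}$. By \eqref{dlogf}, the form $\dlog\Psi(\frac rpB)$ is the class modulo $p$ of
\[
\pm r'^{\,3}\dlog w\wedge\dlog x_1\wedge\dlog x_2\wedge\dlog x_3\wedge\Delta,
\]
where
\[
\Delta=\sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)\;y_1^*\omega_{\sigma(1)}\wedge y_2^*\omega_{\sigma(2)}\wedge y_3^*\omega_{\sigma(3)} .
\]
By the K\"unneth formula, $\Lambda^{\otimes3}$ is the module of global $3$-forms on $\cc^3$, and the same holds on the special fibre. Hence the valuation of $\Delta$ in $\Omega^3_L$ equals that of $\omega_1\wedge\omega_2\wedge\omega_3$. It is at most $3\ve$ by Proposition \ref{ht}.

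The other four factors are multiples of $dt_4,dt_1,dt_2,dt_3$, of valuations $1-\lambda+m$, $m$, $m$, $m$. So the valuation of the whole form is at most
\[
1-\lambda+4m+3\ve<1-\lambda+7m<1 .
\]
The form is therefore non-zero modulo $p$.
\end{proof}

\section{The moduli spaces}

It remains to combine Theorem \ref{constant} with the results of \S6. Let $\Bun^\delta$ be the stack of $\PGL(r)$-bundles of type $\delta$ on $C$. We regard its objects as Azumaya algebras of degree $r$. It is smooth and irreducible.

The general point of $\Bun^\delta$ is stable and has no automorphisms. Indeed, if the projective bundle of a stable vector bundle has an automorphism of prime order $\ell$, then the vector bundle is a direct image from an \'etale cyclic cover of degree $\ell$. Such bundles depend on at most $r^2(g-1)/\ell+1$ parameters, out of $r^2(g-1)+1$. Consequently a dense open subset $U_0\subset M(C,r,\delta)$ is also an open substack of $\Bun^\delta$. Let $\ca$ be the universal Azumaya algebra on $C\times U_0$.

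\begin{lem}\label{point}
Every dense open subset $U\subset U_0$ has a point $z\in U(L)$ with $\Psi\big(\frac rp[\ca_z]\big)\neq0$.
\end{lem}

\begin{proof}
By Proposition \ref{index}, $B$ is the class of a central simple algebra of degree $r$ over $L(C)$. Since $B$ is unramified, a maximal order in it is an Azumaya algebra $\mathcal B$ on $C_L$. As $B(y_0)=0$, the completion of $\mathcal B$ at $y_0$ is the endomorphism algebra of a lattice. Passing to a sublattice of colength one changes the topological type by one and preserves the Brauer class. We may thus assume that $\mathcal B\in\Bun^\delta(L)$.

By \cite[Th\'eor\`eme 6.3]{lmb} there are an $L$-scheme $S$, a smooth morphism $S\to\Bun^\delta_L$, and a point $s_0\in S(L)$ which maps to $\mathcal B$. Restricting the family to $\{y_j\}\times S$, for $0\leq j\leq3$, gives four classes in $\Br(S)$. The henselization of $S$ at $s_0$ has Brauer group $\Br(L)$. So, after replacing $S$ by a connected \'etale neighbourhood to which $s_0$ lifts, we may assume that the four classes are constant. The invariant $\Psi$ then takes the value $\Psi(\frac rpB)$ at every point of $S(L)$, and this is non-zero by Proposition \ref{nonzero}.

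The preimage of $U$ in $S$ is open and non-empty, since $\Bun^\delta_L$ is irreducible. The set $S(L)$ is Zariski dense, since $S$ is smooth and connected, has a rational point, and $L$ is complete. The lemma follows.
\end{proof}

\begin{thm}\label{main}
Let $g\geq3$ and $p>14g-6$, and let $C$ be a curve of genus $g$ over $K$ with good reduction. Then $M(C,r,\delta)$ is not retract rational for any multiple $r$ of $p$ and any $\delta\in\bz/r$.
\end{thm}

\begin{proof}
Suppose that the identity of a dense open subset $U$ factors as $U\to W\to U$, with $W$ open in an affine space. Shrinking $U$, and replacing $W$ by its preimage, we may assume that $U\subset U_0$. Choose $z_0\in U(K)$, and choose $z_1\in U(L)$ as in Lemma \ref{point}. A line through their images in $W(L)$ gives an open subset $V\subset\ba^1_L$ containing $0$ and $1$, and a morphism $V\to U$ which sends $0$ to $z_0$ and $1$ to $z_1$. By Theorem \ref{constant},
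\[
\Psi\big(\tfrac rp[\ca_{z_0}]\big)=\Psi\big(\tfrac rp[\ca_{z_1}]\big)\neq0 .
\]
But $[\ca_{z_0}]$ comes from $\Br(C)$, which is zero by Tsen's theorem. This is a contradiction.
\end{proof}

\begin{cor}\label{complex}
Let $C$ be a smooth connected complex projective curve of genus $g\geq3$. If $r$ is divisible by a prime $p>14g-6$ at which $C$ has good reduction, then no $M(C,r,\delta)$ is retract rational. All but finitely many primes $p$ satisfy these conditions.
\end{cor}

\begin{proof}
Let $K$ be the completion of $\bc$ for a valuation at which $C$ has good reduction. The formation of the moduli space commutes with the extension $K/\bc$, and retract rationality is preserved by it. So the first assertion follows from Theorem \ref{main}.

For the second, choose a smooth proper model of $C$ over a finitely generated normal subring $A\subset\bc$. All but finitely many primes $p$ are non-units in $A$. For such a $p$, a minimal prime ideal over $pA$ defines a discrete valuation of the fraction field whose ring contains $A$. It extends to a real valuation of $\bc$.
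\end{proof}

\subsubsection{Examples}
The Fermat quartic has good reduction at all odd primes, and the Klein quartic at all primes other than $7$. For both curves, $M(C,r,\delta)$ is stably irrational whenever $r$ has a prime factor at least $37$. For instance, the rational variety $\SU_C(37,\xi)$ with $\deg\xi=1$ has a stably irrational quotient by the $37$-torsion of the Jacobian. In any genus $g\geq3$, the curve $y^2=x^{2g+1}-1$ has good reduction at every prime $p>14g-6$.

\begin{rem}
If the special fibre of $\cc$ is ordinary, the $\omega_i$ generate $\Lambda$ and the term $3\ve$ disappears from the proof of Proposition \ref{nonzero}. It is then enough that $4\ve<\lambda$, that is, $p>8g-3$.
\end{rem}

\section{Appendix to Part III}

We prove the identity used in Lemma \ref{local}. It is a form of the classical expansion of a symbol of two principal units; compare \cite{kur}.

\begin{lem}\label{symbol}
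Let $E$ be a complete valued extension of $K$, and let $a,b\in E$ with $v(a)>\ve$, $v(b)>0$ and $b\neq0$. Then there is a $u\in1+ab\,\co_E$ such that
\[
\{1-a,1-b\}=\{u,b\}\quad\text{in }K_2(E)/n .
\]
\end{lem}

\begin{proof}
We may assume that $a\neq0$. Let $X,Y$ be non-zero elements of positive valuation. The elements $\frac{1-X}{1-XY}$ and $\frac{X(1-Y)}{1-XY}$ have sum $1$, and the Steinberg relation for them reads
\[
\{1-X,1-Y\}=\{1-X,1-XY\}+\{1-XY,1-Y\}+\{1-XY,-X\}.
\]
Start from $(X,Y)=(a,b)$ and apply this identity repeatedly to the first two terms on the right. By (F1), $1-Z$ is an $n$-th power once the monomial $Z$ in $a,b$ has large degree. So after finitely many steps, $\{1-a,1-b\}$ is expressed modulo $n$ as a sum of symbols
\[
\{1-a^ib^j,a\}\quad\text{and}\quad\{1-a^ib^j,b\},\qquad i,j\geq1 .
\]
Those of the second kind already have the required form.

For the first kind, note that $v(i)\leq(i-1)\ve$, so that $v(a^ib^j)-v(i)\geq v(ab)>\ve$. By (F1), $1-a^ib^j=z^i$ with $z\in1+ab\,\co_E$. Summing over the $i$-th roots of unity $\zeta\in K$, we get
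\[
\{z,a^ib^j\}=\{z,1-z^i\}=\sum_\zeta\{z,1-\zeta z\}=-\sum_\zeta\{\zeta,1-\zeta z\},
\]
which is zero modulo $n$. Hence $\{1-a^ib^j,a\}=\{z,a^i\}=\{z^{-j},b\}$ in $K_2(E)/n$.
\end{proof}

\end{document}
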